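# Trace reconstruction from exp((log n)^{2+o(1)}) traces, and quasipolynomial bounds in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed $d\ge1$ and $\varepsilon>0$, an arbitrary binary $n\times\dots\times n$ array of dimension $d$ can be reconstructed from $\exp(O(p^{-1}(\log n)^{2d+\varepsilon}))$ traces, where $p$ is the retention probability. For strings and fixed $p$, this lowers the best known exponent of $\log n$ from $3+o(1)$ to $2+o(1)$. For matrices and hypermatrices, it replaces bounds of the form $\exp(n^{c})$ by quasipolynomial ones. It also implies that such an array is determined by its $k$-deck for $k=n^{1/2+o(1)}$ in every fixed dimension, which answers a question of Zhang and Zhong.

## 1. Introduction

Let $[n]=\{1,\dots,n\}$ and $X\in\{0,1\}^{[n]^d}$. Choose independent random sets $I_1,\dots,I_d\subseteq[n]$, each containing each index independently with probability $p$. A *trace* of $X$ is the restriction of $X$ to $I_1\times\dots\times I_d$, with the indices renumbered in order. Its side lengths are observed, but the sets $I_a$ are not. In the *symmetric model* a single random set is used on all axes. The trace reconstruction problem [1, 8] asks how many independent traces are needed to recover an arbitrary $X$, given $n$ and $p$.

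The *$k$-deck* of $X$ is the multiset of its restrictions to all products $I_1\times\dots\times I_d$ with $|I_1|=\dots=|I_d|=k$. The *principal $k$-deck* uses only $I_1=\dots=I_d$.

### Previous results

**Strings.** For fixed $p$, De, O'Donnell and Servedio [4] and Nazarov and Peres [9] improved the bound $\exp(\widetilde O(\sqrt n))$ of [5] to $\exp(O(n^{1/3}))$. Chase [3] obtained $\exp(\widetilde O(n^{1/5}))$. Burudgunte, Valiant and Wang [2] proved the first quasipolynomial bound. The best bound known to us is due to OpenAI [10, 11]:
$$\exp\!\big(O(p^{-1}(\log n)^3(\log\log n)^6)\big).$$
Those papers also give sharper bounds as $p\to1$ and a quasipolynomial-time algorithm. The best lower bound for fixed $p<1$ is $n^{\Omega(\log\log n)}$ [12].

**Matrices and hypermatrices.** For fixed $p$, Krishnamurthy, Mazumdar, McGregor and Pal [8] proved that $\exp(\widetilde O(n^{d/(d+2)}))$ traces suffice. Zhong and Zhang [14] improved the power of $n$ to $3/7$ for $d=2$, to $5/9$ for $d=3$, and to $3/5$ for $d\ge4$.

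**Decks.** The $k$-deck determines $X$ for $k=O(\sqrt n)$ when $d=1$ (Krasikov and Roditty [7]), for $k=O(n^{2/3})$ when $d=2$ (Kós, Ligeti and Sziklai [6]), and for $k=O(n^{d/(d+1)})$ in general (Zhang and Zhong [13]). The papers [13, 14] ask whether $k=O(n^\alpha)$ suffices for some $\alpha<1$ independent of $d$.

### New results

Write $\mathrm{TV}_p(X,Y)$ for the total variation distance between the laws of one trace of $X$ and one trace of $Y$. Logarithms are natural.

**Theorem 1.** For every $d\ge1$ and $\varepsilon>0$ there is a constant $C$ such that, for all $n\ge2$, all $p\in(0,1]$ and all distinct $X,Y\in\{0,1\}^{[n]^d}$,
$$\mathrm{TV}_p(X,Y)\ \ge\ \exp\!\big(-Cp^{-1}(\log n)^{2d+\varepsilon}\big).$$
The same holds in the symmetric model.

**Corollary 2.** In either model, $\exp(O_{d,\varepsilon}(p^{-1}(\log n)^{2d+\varepsilon}))$ traces suffice to reconstruct every $X$ with probability at least $1-2^{-n}$. In particular, for fixed $p$, strings can be reconstructed from $\exp((\log n)^{2+o(1)})$ traces and matrices from $\exp((\log n)^{4+o(1)})$ traces.

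**Corollary 3.** If $C_{d,\varepsilon}\sqrt n\,(\log n)^{d+\varepsilon}\le k\le n$, then every $X\in\{0,1\}^{[n]^d}$ is determined by its $k$-deck. It is also determined by its principal $k$-deck.

Thus every $\alpha>1/2$ answers the question of [13, 14]. Any $\alpha<1/2$ would improve the best known bound for strings.

These results concern sample complexity, not running time. For strings, a gap remains between the lower bound $n^{\Omega(\log\log n)}$ and our upper bound.

### Method and attribution

We follow the multiscale strategy of [2]. It starts at the first disagreement of the two inputs and repeatedly forms products of local statistics, so that the disagreement stays visible at larger and larger scales. The scale can be roughly squared at each step, so there are about $\log_2\log n$ steps.

Several further ingredients appear in [10, 11]: products of at most four Fourier sums with small total frequency, a chain of such products that transports phase information, the Poisson inequality, and (in [11]) interpolation in a strip to pass to the channel. There, each step multiplies the logarithm of the signal by about $8$, which gives the exponent $3$.

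The new ingredients are as follows.

1. We carry statistics at several neighbouring scales and bootstrap between them. If two Fourier sums differ noticeably but have small *relative* difference, then both are large. They are therefore better phase references at the next scale. This reduces the factor $8$ to $4+o(1)$.
2. The scale step is proved for arbitrary bounded real sequences, with no reference to the channel. It can be run along one axis after another.
3. The resulting $d$-dimensional statistic is transferred to the channel all at once. A few slow initial steps on each axis make this cost only a factor $O((\log n)^{\varepsilon}/p)$ in the exponent. Paying $1/p$ once, rather than once per axis, is what gives Corollary 3.

The proof uses no outside results beyond textbook probability and complex analysis.

## 2. Filters and witnesses

Sequences are indexed by $\mathbb Z$. Put $\nabla u(t)=u(t)-u(t-1)$. The Leibniz formula
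$$\nabla^j(fg)(t)=\sum_{l=0}^j\binom jl\nabla^lf(t)\,\nabla^{j-l}g(t-l)$$
gives the following rule, where $\|\cdot\|$ is either the $\ell^1$ or the $\ell^\infty$ norm:

$$\text{if }\|\nabla^jf\|_\infty\le\alpha^j\text{ and }\|\nabla^jg\|\le\beta^j\text{ for }0\le j\le k,\text{ then }\|\nabla^j(fg)\|\le(\alpha+\beta)^j\text{ for }0\le j\le k.\tag{1}$$

For a real $S\ge1$ and an integer $K\ge1$, let $\lambda=e^{-1/S}$ and
$$w(j)=(1-\lambda)^K\binom{j+K-1}{K-1}\lambda^j\quad(j\ge0),\qquad w(j)=0\quad(j<0).$$
The *filter* of scale $S$, order $K$ and frequency $\xi\in\mathbb R$ is
$$F_\xi u(t)=\sum_{j\ge0}w(j)e^{i\xi j}u(t-j).$$
It commutes with translations, and $F_\xi u(t)$ depends only on the values of $u$ up to time $t$.

**Lemma 4.**

(a) $w$ is a probability distribution, and $\|\nabla^jw\|_1\le(2/S)^j$ for $0\le j\le K$.

(b) There is an integer $j_0\in[0,2KS]$ such that $w(j)\ge e^{-(j-j_0)/S}/(6KS)$ for all $j\ge j_0$.

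(c) There is a complex measure $\mu$ of total variation at most $2^K$ such that $w(j)e^{i\xi j}=\int z^j\,d\mu(z)$ for all $j\ge0$. Every $z$ in its support satisfies
$$1-|z|\ge\frac1{4S},\qquad |1-z|\le|\xi|+\frac2S.$$

*Proof.* Note that $1/(2S)\le1-\lambda\le1/S$.

(a) The sequence $w$ is the $K$-fold convolution of the geometric distribution $g(j)=(1-\lambda)\lambda^j$, $j\ge0$, and $\|\nabla g\|_1=2(1-\lambda)$.

(b) The mean of $w$ is $K/(e^{1/S}-1)\le KS$. So at least half its mass lies on the at most $3KS$ integers in $[0,2KS]$. This gives $j_0$ with $w(j_0)\ge1/(6KS)$. Also $w(j+1)\ge\lambda w(j)$ for all $j$.

(c) By Cauchy's formula,
$$w(j)e^{i\xi j}=\frac{(1-\lambda)^K}{2\pi i}\oint_{|y-\lambda|=(1-\lambda)/2}\frac{y^{K-1}}{(y-\lambda)^K}\,(ye^{i\xi})^j\,dy.$$
On the contour, $1-|y|\ge(1-\lambda)/2$ and $|1-y|\le3(1-\lambda)/2$. Take $z=ye^{i\xi}$. ∎

**Definition.** Let $s>0$ and let $k\ge1$ be an integer. A pair $(u,v)$ of real sequences is an *$(s,k)$-witness* if:

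- **(W1)** $u(t)=v(t)$ for all $t<0$;
- **(W2)** $\|\nabla^ju\|_\infty,\ \|\nabla^jv\|_\infty\le(9/s)^j$ for $0\le j\le k$;
- **(W3)** $|u(t)-v(t)|\ge e^{-k}$ for some $t\in[0,3ks]$.

The case $j=0$ of (W2) says that $u$ and $v$ take values in $[-1,1]$.

## 3. The scale step

Fix $\gamma\in(0,1/100]$. Put $Q=1200/\gamma^2$, and let $J$ be the least integer with $\gamma4^{J-1}\ge3$.

**Proposition 5.** Let $k$ be sufficiently large in terms of $\gamma$, and put $K=\lceil(4+31\gamma)k\rceil$. Let $s>0$ and $S$ satisfy
$$\max(1,Q^{J+1}s)\le S\le e^{\gamma k}\min(1,s).\tag{2}$$
Suppose that $(u_b,v_b)$ is a $(Q^bs,k)$-witness for each $b=0,\dots,J$. Then there is an $(S,K)$-witness of the form
$$u=\operatorname{Re}\Big(c\prod_jF_{\xi_j}u_{b_j}\Big),\qquad v=\operatorname{Re}\Big(c\prod_jF_{\xi_j}v_{b_j}\Big).\tag{3}$$
Here $|c|=1$, the product has between one and four factors, the filters have scale $S$ and order $K$, and $|\xi_j|\le400/s$. Moreover, (W3) holds for $(u,v)$ at a time $T\ge S$.

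*Proof.* Take $j_0$ from Lemma 4(b) and put $T=j_0+\lceil\gamma kS\rceil$. Then $S\le T\le3KS$. By Lemma 4(b) and (2), for large $k$,
$$w(T-t)\ge\frac{e^{-\gamma k-1}}{6KS}\ge2e^{-3\gamma k}\qquad(0\le t\le\gamma kS).\tag{4}$$
Define
$$U_b(\xi)=F_\xi u_b(T),\qquad V_b(\xi)=F_\xi v_b(T),\qquad D_b=U_b-V_b.$$
We have $|U_b|,|V_b|\le1$. Since the sequences are real, $\overline{U_b(\xi)}=U_b(-\xi)$, and likewise for $V_b$. Finally, put
$$s_b=Q^bs,\qquad B_b=400/s_b,\qquad \delta=e^{-(2+14\gamma)k}>e^{-3k}.$$

**Step 1: pairs of frequencies with a prescribed difference.** We show that for $0\le b\le J$ and every real $\eta$ with $|\eta|\le B_{b+1}$, there is $\xi$ with $|\xi|,|\xi+\eta|\le B_b$ and
$$|D_b(\xi)|\ge\delta,\qquad|D_b(\xi+\eta)|\ge\delta,\qquad|D_b(\xi)D_b(\xi+\eta)|\ge\delta.\tag{5}$$

Let $f(t)=\frac12(u_b(t)-v_b(t))\,w(T-t)$. By (W1), $f$ is supported on $[0,T]$. The polynomial $E(z)=\sum_tf(t)z^t$ satisfies $|E|\le1$ on the closed unit disc, and
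$$|D_b(\xi)|=2|E(e^{-i\xi})|.$$
By (W3) and (4), there is $t\le3ks_b\le\gamma kS$ with $|f(t)|\ge e^{-(1+3\gamma)k}$. Cauchy's estimate on the circle of radius $r=e^{-\gamma/s_b}$ gives a point $z_0$ with $|z_0|=r$ and
$$|E(z_0)|\ge|f(t)|\,r^t\ge e^{-(1+6\gamma)k}.$$

Let $H$ be the Poisson integral of the boundary values of $-\log|E|$. It is nonnegative and harmonic in the unit disc. Since $\log|E|$ is subharmonic,
$$H(z_0)\le-\log|E(z_0)|\le(1+6\gamma)k.$$
We have $|\eta|\le B_{b+1}=\gamma^2/(3s_b)$, so
$$\frac{|z_0e^{-i\eta}-z_0|}{1-r}\le\frac{|\eta|}{e^{\gamma/s_b}-1}\le\frac\gamma3.$$
Harnack's inequality in the disc of radius $1-r$ about $z_0$ gives $H(z_0e^{-i\eta})\le(1+\gamma)H(z_0)$. Hence
$$H(z_0)+H(z_0e^{-i\eta})\le(2+\gamma)(1+6\gamma)k\le(2+14\gamma)k.$$
The left side is an average of $-\log|E(z)E(ze^{-i\eta})|$ over the unit circle. So some $\xi\in[-\pi,\pi]$ satisfies
$$|E(e^{-i\xi})E(e^{-i(\xi+\eta)})|\ge\delta.$$
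Each factor is at most $1$, so each is at least $\delta$. This proves (5).

It remains to bound $\xi$. By (1), (W2) and Lemma 4(a), we have $\|\nabla^kf\|_1\le(11/s_b)^k$. Therefore
$$(2|\xi|/\pi)^k\,e^{-3k}\le|1-e^{-i\xi}|^k\,|E(e^{-i\xi})|\le(11/s_b)^k.$$
This gives $|\xi|\le348/s_b$, and hence $|\xi|,|\xi+\eta|\le B_b$.

**Step 2: some product with small total frequency separates the two sides.** Call a product $\prod_jU_{b_j}(\xi_j)$ *balanced* if it has between one and four factors, all $|\xi_j|\le B_0$, and $|\sum_j\xi_j|\le1/S$. Put $\tau=e^{-K}$. Suppose, for a contradiction, that
$$\Big|\prod_jU_{b_j}(\xi_j)-\prod_jV_{b_j}(\xi_j)\Big|\le\tau\quad\text{for every balanced product.}\tag{6}$$

Let $N=\lceil B_0S\rceil$, so that $N\le401e^{\gamma k}$ by (2). Since $\tau/\delta^2\le e^{-3\gamma k}$, for large $k$ we have
$$\Lambda:=16N\tau/\delta^2\le4^{-4}e^{-\gamma k}.$$
In particular $\tau\le\delta^2/64$. Define $\theta_0=4$ and $\theta_{b+1}=\Lambda\theta_b^4$. Then $\theta_1\le e^{-\gamma k}$ and $\theta_{b+1}\le\theta_b^4$. So $\theta_b\le1$ for $b\ge1$, and $\theta_J\le e^{-3k}<\delta$ by the choice of $J$.

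We prove by induction on $b\le J$ that
$$|D_b(\xi)|\le\theta_b\,|U_b(\xi)|\qquad\text{whenever }|\xi|\le B_b\text{ and }|D_b(\xi)|\ge\delta.\tag{7}$$

For $b=0$, apply (6) to $U_0(\xi)U_0(-\xi)$. This gives $|V_0(\xi)|\le|U_0(\xi)|+\sqrt\tau$. Since $\sqrt\tau\le\delta/2\le|D_0(\xi)|/2$, we get $|D_0(\xi)|\le4|U_0(\xi)|$.

Now assume (7) for some $b<J$. Fix $\eta$ with $|\eta|\le B_{b+1}$ and $|D_{b+1}(\eta)|\ge\delta$. For $j=1,\dots,N$, apply Step 1 with index $b$ and difference $j\eta/N$ to obtain a frequency $\xi_j$. Set
$$A_j=U_b(\xi_j+j\eta/N)\,U_b(-\xi_j),\qquad A_j'=V_b(\xi_j+j\eta/N)\,V_b(-\xi_j),$$
and set $A_0=A_0'=1$. By (5) and (7),
$$|A_j|\ge\delta/\theta_b^2.$$
This holds for $j=0$ as well, because $|A_0|\ge|A_1|$.

Put $c_j=A_j'/A_j$. The product $A_{j+1}\overline{A_j}$ has at most four factors and total frequency $\eta/N$, so it is balanced. Thus (6) gives
$$|1-c_{j+1}\overline{c_j}|\le\beta:=\tau\theta_b^4/\delta^2,\qquad\text{where }16N\beta=\theta_{b+1}\le1.$$
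Hence $c_{j+1}\overline{c_j}=e^{\omega_j}$ with $|\omega_j|\le2\beta$. Starting from $c_0=1$, we obtain $c_N=e^{\omega}$ with $|\omega|\le2N\beta\le1/8$. Consequently
$$|1-1/\overline{c_N}|\le4N\beta,\qquad|1/c_N|\le2.$$

The product $U_{b+1}(\eta)\overline{A_N}$ has three factors and total frequency zero. So (6) also gives
$$|U_{b+1}(\eta)-\overline{c_N}\,V_{b+1}(\eta)|\le\tau/|A_N|\le16\tau/\delta\le\delta/4.$$
Dividing by $\overline{c_N}$ and using the previous display,
$$|D_{b+1}(\eta)|\le4N\beta\,|U_{b+1}(\eta)|+\delta/2.$$
Since $\delta\le|D_{b+1}(\eta)|$, it follows that
$$|D_{b+1}(\eta)|\le8N\beta\,|U_{b+1}(\eta)|\le\theta_{b+1}|U_{b+1}(\eta)|.$$
This completes the induction.

Step 1 with $b=J$ and $\eta=0$ gives $\xi$ with $|\xi|\le B_J$ and $|D_J(\xi)|\ge\delta$. Then (7) gives $\delta\le\theta_J$, a contradiction. So (6) fails for some balanced product.

**Step 3: the new witness.** Use that product in (3), and choose $c$ so that $|u(T)-v(T)|>\tau$. This is (W3). Property (W1) holds because filters depend only on the past.

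For (W2), write $F_\xi u_b(t)=e^{i\xi t}\,(w*\tilde u)(t)$, where $\tilde u(t)=e^{-i\xi t}u_b(t)$. By Lemma 4(a), $\|\nabla^j(w*\tilde u)\|_\infty\le(2/S)^j$ for $j\le K$. The product in (3) consists of at most four such convolutions and one exponential $e^{i\eta t}$ with $|\eta|\le1/S$. By (1), its $j$-th difference is bounded by $(9/S)^j$ for $j\le K$. The same applies to $v$. ∎

## 4. Forest statistics and the deletion channel

Extend arrays by zero to $\mathbb Z^d$. A *forest statistic* is specified by the following data.

- For each axis $a\in[d]$, a finite rooted tree whose root has a fixed integer position $n_a\ge n$. The non-root vertices of these trees are called *nodes*.
- For each node $\nu$, a complex number $z_\nu$ with $|z_\nu|<1$.
- A finite list $\mathcal L$ of $d$-tuples of nodes, each containing one node from each axis.

A *placement* gives each node an integer position $t_\nu\ge1$ that is at most the position of its parent. Let $g_\nu\ge0$ be the distance from $\nu$ to its parent. The value of the statistic is the finite sum
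$$\Phi(X)=\sum_{\text{placements}}\ \prod_{(\nu_1,\dots,\nu_d)\in\mathcal L}X(t_{\nu_1},\dots,t_{\nu_d})\ \prod_\nu z_\nu^{g_\nu}.$$

**Proposition 6.** Let $\Phi$ have $m\ge1$ nodes, and let $\rho\ge1$. Suppose that for every set of nodes, the product $\zeta$ of their parameters $z_\nu$ satisfies
$$|1-\zeta|^2\le\rho\,(1-|\zeta|^2).\tag{8}$$
Put $\alpha_\nu=1-|z_\nu|$ and $W=\prod_\nu\alpha_\nu^{-1}$. Then, in either model,
$$|\Phi(X)-\Phi(Y)|\le2(800m)^m\,W\cdot\mathrm{TV}_p(X,Y)^{p/(3\rho)}.$$

*Proof.* A *site* is a pair $(a,j)$ with $a\in[d]$ and $j\ge1$. In the symmetric model, sites with the same $j$ are identified. Sites with $j\le n$ are *genuine*; the channel retains them independently with probability $p$. We declare all other sites to be retained.

In a given placement, a node $\nu$ of axis $a$ *occupies* the site $(a,t_\nu)$ and *covers* the sites $(a,j)$ with $t_\nu<j\le t_\nu+g_\nu$. Let $\zeta_\sigma$ be the product of $z_\nu$ over the nodes covering the site $\sigma$. Then
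$$\prod_\nu z_\nu^{g_\nu}=\prod_\sigma\zeta_\sigma.$$

**A deformation.** Let $\theta$ range over the strip $-1/(4\rho)\le\operatorname{Re}\theta\le1/(2p)$. For $\zeta$ as in (8), write $y=1-\zeta$ and define
$$\zeta(\theta)=1-\frac{y}{1+\theta y},\qquad\omega(\theta)=1-\frac{y}{p(1+\theta y)}.$$
These functions have no poles in the strip, since $\operatorname{Re}(1/y)\ge1/2$ when $y\ne0$. They satisfy
$$\zeta(0)=\zeta,\qquad1-p+p\,\omega(\theta)=\zeta(\theta).\tag{9}$$
Direct computation and (8) give, throughout the strip,
$$1-|\zeta(\theta)|^2=\frac{1-|\zeta|^2+2|y|^2\operatorname{Re}\theta}{|1+\theta y|^2}\ \ge\ \frac{1-|\zeta|^2}{2(1+2|\theta|)^2}.$$
On the right boundary $\operatorname{Re}\theta=1/(2p)$ we also have
$$1-|\omega(\theta)|^2=\frac{2\operatorname{Re}y}{p\,|1+\theta y|^2}\ \ge\ \frac{1-|\zeta|^2}{(1+2|\theta|)^2}.$$

For every node $\nu$ covering $\sigma$ we have $1-|\zeta_\sigma|^2\ge\alpha_\nu$, and there are at most $m$ such nodes. Put $\Gamma=4m(1+2|\theta|)^2$. Using $|x|\le e^{-(1-|x|^2)/2}$, we get
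$$|\zeta_\sigma(\theta)|\le\prod_{\nu\text{ covers }\sigma}e^{-\alpha_\nu/\Gamma}\tag{10}$$
throughout the strip. The same bound holds for $|\omega_\sigma(\theta)|$ on the right boundary.

Define $\Phi_\theta$ by replacing every $\zeta_\sigma$ by $\zeta_\sigma(\theta)$. It is holomorphic in $\theta$, and $\Phi_0=\Phi$. A placement is determined by its distances $g_\nu$. Also $1+2|\theta|\le6|1+\theta|$ in the strip. So (10) gives
$$|\Phi_\theta(X)|\le\prod_\nu\sum_{g\ge0}e^{-\alpha_\nu g/\Gamma}\le(2\Gamma)^mW\le(288m)^m\,|1+\theta|^{2m}\,W.\tag{11}$$

**An unbiased estimator.** Let $\operatorname{Re}\theta=1/(2p)$. Define $Z_\theta$ as a sum over the placements all of whose occupied sites are retained. Each summand is the usual product of entries of $X$, multiplied by one weight for each retained site $\sigma$:

- $\zeta_\sigma(\theta)/p$ if $\sigma$ is genuine and occupied;
- $\omega_\sigma(\theta)$ if $\sigma$ is genuine and unoccupied;
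- $\zeta_\sigma(\theta)$ if $\sigma$ is not genuine.

By independence and (9), $\mathbb E Z_\theta=\Phi_\theta(X)$.

Renumber the retained sites of each axis consecutively. The placements in $Z_\theta$ become exactly the placements on the zero-extended trace, with the root of axis $a$ at position $|I_a|+n_a-n$. Occupation and covering of retained sites are preserved, and the genuine sites are the first $|I_a|$. Hence $Z_\theta$ is a function of the trace alone, and it is the same function for $X$ and for $Y$.

The calculation in (11), with distances measured after renumbering, gives
$$|Z_\theta|\le p^{-m}(288m)^m\,|1+\theta|^{2m}\,W.$$

**Interpolation.** Let
$$G(\theta)=\frac{\Phi_\theta(X)-\Phi_\theta(Y)}{2(288m)^m\,W\,(1+\theta)^{2m}}.$$
By (11), $|G|\le1$ on the strip. By the estimator, $|G|\le p^{-m}\,\mathrm{TV}_p(X,Y)$ on its right boundary. Hadamard's three-lines theorem gives
$$|G(0)|\le\big(p^{-m}\,\mathrm{TV}_p(X,Y)\big)^{\chi},\qquad\chi=\frac{p}{p+2\rho}\in\Big[\frac p{3\rho},\,p\Big].$$
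Finally, $p^{-m\chi}\le p^{-mp}\le e^m$ and $288e<800$. ∎

## 5. Proof of Theorem 1

Fix $d$ and $\varepsilon\in(0,1)$. Since $\varepsilon$ is arbitrary, it suffices to prove the theorem with exponent $2d+(d+3)\varepsilon$. Constants below depend only on $d$ and $\varepsilon$.

We may assume that $n$ is large. Indeed, all indices are retained with probability at least $p^{dn}\ge e^{-dn/p}$, which proves the theorem for bounded $n$.

### Parameters

Choose $\gamma\in(0,1/100]$ with $4+32\gamma\le2^{2+\varepsilon}$, and take $Q$ and $J$ as in Section 3. Put
$$L=\log n,\qquad R=L^{\varepsilon},\qquad M=L^{3d}.$$
Define scales by
$$S_0=Q^{-J},\qquad S_{l+1}=\max\big(RS_l,\ S_l^2/M\big),$$
and let $h$ be the least index with $S_h\ge n$.

By induction, $S_l\le R^{2^l}$. After $O(1)$ steps we have $S_l\ge M^2$, and from then on $\log(S_l/M)$ at least doubles at each step. Hence
$$h\le\log_2L+O(1).$$

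Define $k_0=\lceil R\rceil$ and $k_{j+1}=\lceil(4+31\gamma)k_j\rceil$. Then $4k_j\le k_{j+1}\le2^{2+\varepsilon}k_j$, so
$$\kappa:=k_{dh}=O\big(L^{2d+(d+1)\varepsilon}\big).\tag{12}$$

### One axis

Fix $a\in[d]$. Let $x,y$ be sequences with values in $[-1,1]$ and support in $[n]$. Suppose that they agree before some position $t_*\in[n]$ and that
$$|x(t_*)-y(t_*)|\ge e^{-k_{(a-1)h}}.$$
Translate $t_*$ to $0$. Since $\|\nabla^jx\|_\infty,\|\nabla^jy\|_\infty\le2^j$ and $Q^bS_0\le1$, the pair is a $(Q^bS_0,k_{(a-1)h})$-witness for each $b=0,\dots,J$.

For $l=0,\dots,h-1$ in turn, apply Proposition 5 with
$$s=S_l,\qquad k=k_{(a-1)h+l},$$
once for each target scale $S=Q^bS_{l+1}$, $b=0,\dots,J$. This produces the $J+1$ witnesses needed at the next step. Condition (2) holds for large $n$. Its first inequality follows from $R\ge Q^{J+1}$, and its second from
$$\frac{S}{\min(1,s)}\le Q^{2J}R^{2^{l+1}}\le e^{\gamma4^lR}\le e^{\gamma k}.$$

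At the end we have an $(S_h,k_{ah})$-witness for which (W3) holds at a time at least $S_h\ge n$. Undo the translation, and call this time $n_a$. Then $n_a\ge n$.

The witness is obtained by applying one and the same expression to $x$ and to $y$. This expression consists of $h$ nested layers of the form (3). Evaluating it at time $n_a$ defines a functional $\Psi_a$ on sequences. It maps $[-1,1]$-valued sequences into $[-1,1]$, maps the zero sequence to $0$, and satisfies
$$|\Psi_a(x)-\Psi_a(y)|\ge e^{-k_{ah}}.\tag{13}$$

### All axes

Among the positions where $X$ and $Y$ differ, choose $(t_1^*,\dots,t_d^*)$ by minimizing the last coordinate first, then the one before it, and so on. Put $X^{(0)}=X$, and define successively
$$X^{(a)}(t_{a+1},\dots,t_d)=\Psi_a\big(X^{(a-1)}(\,\cdot\,,t_{a+1},\dots,t_d)\big).$$
Define $Y^{(a)}$ with the same functionals. Here $\Psi_a$ is the functional constructed above for
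$$x=X^{(a-1)}(\,\cdot\,,t^*_{a+1},\dots,t^*_d),\qquad y=Y^{(a-1)}(\,\cdot\,,t^*_{a+1},\dots,t^*_d).$$

These sequences satisfy the required hypotheses with $t_*=t_a^*$. The value $x(t)$ depends only on the entries of $X$ whose last coordinates are $(t,t^*_{a+1},\dots,t^*_d)$. For $t<t_a^*$ these entries agree with those of $Y$. At $t=t_a^*$ the two sequences differ by $1$ if $a=1$, and otherwise by at least $e^{-k_{(a-1)h}}$, by (13) for the previous axis.

We arrive at two real numbers with
$$|X^{(d)}-Y^{(d)}|\ge e^{-\kappa}.\tag{14}$$

### Extracting a forest statistic

Write out the expression for $X^{(d)}$ as a tree, duplicating repeated subexpressions. It has $dh$ layers of filters. Layer $j$, counted from the inside, contains at most $4^{dh-j+1}$ filters, each of order $k_j$. Let $m$ be the total number of filters, and let $K_\nu$ be the order of the filter $\nu$. Since $k_{j+1}\ge4k_j$,
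$$m\le2\cdot4^{dh}\le\min(M,2\kappa),\qquad\sum_\nu K_\nu\le4dh\kappa.\tag{15}$$
Here we used $4^{dh}=O(L^{2d})$.

Expand each $\operatorname{Re}(cP)$ as $(cP+\bar c\bar P)/2$. The inputs to each layer are real, so $\bar P$ is $P$ with its frequencies negated. Then use Lemma 4(c) to write each filter as an integral of the operators $u\mapsto\sum_{g\ge0}z^gu(\,\cdot-g)$.

Each resulting term is a forest statistic, as follows.

- Its nodes are the filters. The position of a node is the time at which that filter reads its input.
- The parent of a filter is the nearest enclosing filter on the same axis. If there is none, it is the root of that axis, at position $n_a$.
- Each occurrence of $X$ contributes to $\mathcal L$ the tuple formed by its nearest enclosing filter on each axis.

Only positive positions contribute, because all intermediate sequences vanish at times $t\le0$.

Thus $X^{(d)}-Y^{(d)}$ is an integral of differences $\Phi(X)-\Phi(Y)$ against a measure of total variation at most $\prod_\nu2^{K_\nu}$. By (14) and (15), one of these forest statistics satisfies
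$$|\Phi(X)-\Phi(Y)|\ge e^{-\kappa}\,2^{-4dh\kappa}.\tag{16}$$

### Checking condition (8)

Consider a node created in the step from $S_l$ to $S_{l+1}$, by a filter of scale $S\in[S_{l+1},Q^JS_{l+1}]$. Lemma 4(c) and the frequency bound in Proposition 5 give
$$\alpha_\nu=1-|z_\nu|\ge\frac1{4S},\qquad|1-z_\nu|\le\frac{402}{S_l}.$$
Either $S_{l+1}=RS_l$ or $S_{l+1}=S_l^2/M$. Accordingly, for a constant $C_1$, either
$$|1-z_\nu|\le C_1R\,\alpha_\nu\qquad\text{or}\qquad|1-z_\nu|^2\le C_1\alpha_\nu/M.$$

Take any set of nodes. Let $\zeta$ be the product of their $z_\nu$, and let $\alpha$ be the sum of their $\alpha_\nu$. We have $|1-\zeta|\le2$ and $|1-\zeta|\le\sum|1-z_\nu|$. Applying Cauchy–Schwarz and $m\le M$ to the nodes of the second kind, we get
$$|1-\zeta|\le\min(2,C_1R\alpha)+\sqrt{C_1\alpha}\le\sqrt{2C_1R\alpha}+\sqrt{C_1\alpha}.$$
So $|1-\zeta|^2=O(R\min(\alpha,1))$. On the other hand,
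$$1-|\zeta|^2\ge1-e^{-\alpha}\ge\tfrac12\min(\alpha,1).$$
Thus (8) holds with $\rho=O(R)$.

### Conclusion

By (2), each node satisfies $\log(1/\alpha_\nu)\le\log(4S)\le K_\nu$. So $W\le e^{4dh\kappa}$ by (15). Proposition 6 and (16) now give
$$e^{-\kappa}2^{-4dh\kappa}\le2(800m)^m\,e^{4dh\kappa}\,\mathrm{TV}_p(X,Y)^{p/(3\rho)}.$$
We have $h=O(\log L)$ and, by (15), $m\log(800m)=O(\kappa\log L)$. Together with (12), this yields
$$\log\frac1{\mathrm{TV}_p(X,Y)}=O\big(p^{-1}R\,\kappa\log L\big)=O\big(p^{-1}L^{2d+(d+3)\varepsilon}\big).$$
The argument applies to both models, so Theorem 1 is proved. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** Let $\Delta$ be the lower bound in Theorem 1. For each pair of distinct arrays, fix an event whose probabilities under their two trace laws differ by at least $\Delta$. There are at most $4^{n^d}$ such events.

Take $O(n^d/\Delta^2)$ traces. By Hoeffding's inequality and a union bound, with probability at least $1-2^{-n}$ the empirical frequency of each of these events is within $\Delta/3$ of its true probability. In that case the true array is the only one whose probabilities all lie within $\Delta/3$ of the empirical frequencies. Output it. ∎

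**Proof of Corollary 3.** Suppose that distinct arrays $X,Y$ have the same $k$-deck. Let $k_1,\dots,k_d\le k$. Each product of index sets of sizes $k_1,\dots,k_d$ is contained in exactly $\prod_a\binom{n-k_a}{k-k_a}$ products of $k$-element sets. Hence $X$ and $Y$ have the same multiset of $k_1\times\dots\times k_d$ subarrays.

Conditional on its side lengths, a trace is a uniform element of this multiset. So the two trace laws agree on all traces whose side lengths are at most $k$. Taking $p=k/(e^2n)$, we obtain
$$\mathrm{TV}_p(X,Y)\le d\binom nkp^k\le d\Big(\frac{enp}k\Big)^k=de^{-k}.$$
Comparison with Theorem 1 gives
$$k(k-\log d)\le Ce^2\,n(\log n)^{2d+\varepsilon}.$$
Therefore $k=O(\sqrt n\,(\log n)^{d+\varepsilon/2})$, which proves the statement for $k$-decks. For principal decks, the same argument applies in the symmetric model. ∎

## References

1. T. Batu, S. Kannan, S. Khanna and A. McGregor, *Reconstructing strings from random traces*, SODA 2004.
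2. A. Burudgunte, P. Valiant and H. Wang, *Quasipolynomial trace reconstruction*, arXiv:2607.04073, 2026.
3. Z. Chase, *Separating words and trace reconstruction*, STOC 2021.
4. A. De, R. O'Donnell and R. Servedio, *Optimal mean-based algorithms for trace reconstruction*, STOC 2017.
5. T. Holenstein, M. Mitzenmacher, R. Panigrahy and U. Wieder, *Trace reconstruction with constant deletion probability and related results*, SODA 2008.
6. G. Kós, P. Ligeti and P. Sziklai, *Reconstruction of matrices from submatrices*, Math. Comp. 78 (2009).
7. I. Krasikov and Y. Roditty, *On a reconstruction problem for sequences*, J. Combin. Theory Ser. A 77 (1997).
8. A. Krishnamurthy, A. Mazumdar, A. McGregor and S. Pal, *Trace reconstruction: generalized and parameterized*, IEEE Trans. Inform. Theory 67 (2021).
9. F. Nazarov and Y. Peres, *Trace reconstruction with $\exp(O(n^{1/3}))$ samples*, STOC 2017.
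10. OpenAI, *A latest-anchor induction with spectrally compact masks for worst-case trace reconstruction*, preprint, github.com/openai/math, October 2026.
11. OpenAI, *Uniform quasipolynomial-time trace reconstruction*, preprint, github.com/openai/math, October 2026.
12. OpenAI, *Quantitative lower bounds for trace reconstruction*, preprint, github.com/openai/math, September 2026.
13. X. Zhang and W. Zhong, *Reconstruction of hypermatrices from subhypermatrices*, arXiv:2401.03906, 2024.
14. W. Zhong and X. Zhang, *Trace reconstruction of matrices and hypermatrices*, arXiv:2407.11795, 2024.
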